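\documentclass[a4paper, reqno]{amsart}
\usepackage{amsmath, amssymb, enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{key estimate}{Key estimate}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bg}{\boldsymbol{\gamma}}

\title[Directional maximal functions and nested varieties]{A note on directional maximal functions and nested families of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

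\begin{document}

\begin{abstract}
The maximal operator over segments of all lengths, pointing in $N$ directions taken from an $m$-dimensional algebraic variety, is shown to have $L^2$ norm $O(N^{(m-1)/(2m)}(\log N)^{1/m})$. The power of $N$ is sharp for every $m$, and for curves so is the logarithm. This answers a question of Di Plinio and Parissis. A polylogarithmic bound is also obtained for any curve which meets each hyperplane a bounded number of times. The proofs follow each direction through a nested family of varieties, chosen at random according to the Fourier transform of the input.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result} Given $n \geq 2$ and a finite set $V \subset \R^n$, the \textit{directional maximal operator} $M_V$ is defined by
\begin{equation*}
M_V f(x) := \max_{v \in V}\, \sup_{r>0} \frac{1}{2r}\int_{-r}^{r} |f(x - tv)|\,\ud t.
\end{equation*}
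A basic problem is to determine how fast the $L^2$ operator norm $\|M_V\|$ can grow with $N = \#V$ when no separation is imposed on the directions. In the plane the answer is $\log N$, by a theorem of Katz \cite{Katz}. See \cite{DPsurvey} for a survey of the subject and of its links with Kakeya sets and differentiation theory.

In higher dimensions the answer depends on where the directions lie, and it is natural to confine $V$ to a variety $Z$ of dimension $m$. Standard examples then show that the norm can be as large as
\begin{equation}\label{expected}
\log N \quad \textrm{if $m = 1$}, \qquad\qquad N^{\frac{m-1}{2m}} \quad \textrm{if $m \geq 2$.}
\end{equation}
Di Plinio and Parissis \cite{DPvarieties} proved matching upper bounds, up to a factor $N^{\varepsilon}$, for the operator in which the length $r$ is frozen. Much less is known for $M_V$ itself. The recent paper \cite{DPcurves} treats the case $m=1$, with a bound of $\exp(c_n\sqrt{\log N})$ times a power of the degree, and deduces a nearly sharp estimate for $Z = S^2 \subset \R^3$. The extension to varieties of dimension at least two is raised there as a question \cite[\S1 and Remark 8.2]{DPcurves}. The following theorem answers it, and also gives the optimal bound for curves.

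\begin{theorem}\label{main thm} Let $1 \leq m \leq n$ and $D, N \geq 2$. Suppose $Z \subseteq \R^n$ is a semialgebraic set of dimension at most $m$ and complexity at most $D$. If $V \subseteq Z$ and $\#V \leq N$, then
\begin{equation*}
\|M_V\| \leq D^{C_n} N^{\frac{m-1}{2m}} (\log N)^{\frac{1}{m}},
\end{equation*}
where $C_n$ depends only on $n$.
\end{theorem}

Complexity is defined in \S\ref{alg sec}. A real variety cut out by polynomials of degree at most $D$ has complexity at most $2D$, and may be singular or reducible.

The appendix shows that \eqref{expected} is attained on \textit{every} $m$-dimensional semialgebraic subset of the sphere. Thus the dependence on $N$ in Theorem~\ref{main thm} is best possible when $m=1$. When $m \geq 2$ the power of $N$ is best possible, but it is not claimed that the factor $(\log N)^{1/m}$ is needed. Earlier results are collected in Figure~\ref{table}.

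\begin{figure}[h]
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{ ||c|c|c|c|| }
\hline
Directions & Lengths & Growth in $N$ & \\
\hline
$S^1 \subset \R^2$ & all & $\log N$ & Katz \cite{Katz} \\
dimension $m$ & one & $N^{\frac{m-1}{2m} + \varepsilon}$ & Di Plinio--Parissis \cite{DPvarieties} \\
$S^2 \subset \R^3$ & all & $N^{\frac14}(\log N)^{O(1)}$ & Di Plinio--Parissis \cite{DPcurves} \\
dimension $1$ & all & $\exp(c_n \sqrt{\log N})$ & Di Plinio--Parissis \cite{DPcurves} \\
\hline
dimension $1$ & all & $\log N$ & Theorem~\ref{main thm} \\
dimension $m$ & all & $N^{\frac{m-1}{2m}}(\log N)^{\frac1m}$ & Theorem~\ref{main thm} \\
\hline
\end{tabular}
\caption{$L^2$ bounds for arbitrary $N$-point subsets of a variety.}
\label{table}
\end{figure}

\subsection{Curves with finitely many crossings} The case $m=1$ belongs to an older problem. C\'ordoba \cite{Cordoba} studied tubes whose directions lie on a curve which meets every hyperplane a bounded number of times. Under this hypothesis Christ, Duoandikoetxea and Rubio de Francia \cite{CDR} proved a logarithmic bound for the maximal directional Hilbert transform, and they expected the same to hold for $M_V$ (see \cite[p.~202]{CDR} and the account in \cite{DPcurves}). Bounds of the form $N^{\varepsilon}$ are proved in \cite{DPcurves} when the curve is algebraic, or satisfies further geometric conditions such as doubling of its curvatures. It turns out that the crossing hypothesis alone gives a polylogarithmic bound.

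A sequence $v_1, \dots, v_N \in \R^n$ is said to be \textit{$D$-crossing} if, for every $\xi \in \R^n$, the non-zero terms of $(\xi \cdot v_j)_{j=1}^N$ change sign at most $D$ times. This holds for points taken in order along a continuous curve which meets each hyperplane through the origin at most $D$ times.

\begin{theorem}\label{crossing thm} Let $n \geq 3$, $N \geq 2$ and $\varepsilon > 0$. If $V$ is the set of terms of a $D$-crossing sequence of length $N$ in $\R^n$, then
\begin{equation*}
\|M_V\| \leq C_{n,D,\varepsilon} (\log N)^{n-2+\varepsilon}.
\end{equation*}
\end{theorem}

For $n = 3$ this is the expected bound up to the $\varepsilon$. For $n \geq 4$ it falls short of a single logarithm, which is obtained here only for algebraic curves.

\subsection{Nested families of varieties} The polynomial partitioning method of Guth \cite{Guth} descends through varieties of decreasing dimension. In their work on Fourier restriction, Hickman and Zahl \cite{HZ}, building on \cite{HRZ, Zahl}, showed the value of remembering the whole descent. A tube which reaches the end is tangent to an entire chain $S_0 \supset S_1 \supset \cdots$, each member at its own scale, and this says more than tangency to the last member alone.

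A similar chain appears here in the space of directions. A direction $v \in Z$ is moved to a nearby point of a hypersurface $Z_1 \subset Z$, then to a point of some $Z_2 \subset Z_1$, and so on. In the switching argument of \cite{DPsubspace} only the new direction is retained, and the discrepancy is absorbed by an isotropic thickening. This is wasteful at frequencies whose orthogonal hyperplanes are nearly tangent to a curved $Z$. In the present argument each move instead leaves behind a frame of $n$ vectors, each at its own scale, and these frames are carried through all subsequent moves.

The nested polynomial Wolff axioms, which count the directions compatible with a given chain, are not themselves invoked. What must be counted here is the number of chains, together with the mass of the frequencies for which a move is illegitimate. Both are controlled by choosing the varieties at random, according to the measure $|\hat{f}(\xi)|^2\,\ud \xi$. This use of sampling is borrowed from computational geometry \cite{CS, Matousek}.

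\subsection{Multiparameter estimates} In order to carry the frames along, a stronger statement is proved. For a $k$-tuple $\bv = (v_1, \dots, v_k)$ of vectors in $\R^n$ define
\begin{equation*}
\cM_{\bv} f(x) := \sup_{r_1, \dots, r_k \in \{0\} \cup 2^{\Z}} 2^{-k} \int_{[-1,1]^k} \Big|f\Big(x - \sum_{i=1}^k t_i r_i v_i\Big)\Big| \,\ud t.
\end{equation*}

\begin{theorem}\label{multi thm} Let $m, k \geq 1$ and $E, N \geq 2$. Suppose $\bg \colon \R^m \to (\R^n)^k$ is a semialgebraic map of complexity at most $E$. If $W \subset \R^m$ and $\#W \leq N$, then
\begin{equation*}
\Big\| \max_{s \in W} \cM_{\bg(s)} \Big\| \leq E^{C_{n,m,k}} N^{\frac{m-1}{2m}} (\log N)^{\frac1m}.
\end{equation*}
\end{theorem}

The exponents of $N$ and $\log N$ do not depend on $k$, which is what allows the induction on $m$ to close. The theorem also covers averages over boxes and plates whose orientations lie on a variety.

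\subsection{Structure of the article} Notation is fixed in \S\ref{notation sec}. The analytic lemmas, and the standard facts from real algebraic geometry which are assumed, appear in \S\ref{prelim sec}. In \S\ref{overview sec} the construction of the frames is stated and used to prove Theorems~\ref{multi thm} and~\ref{main thm}. The construction is carried out in \S\ref{frames sec}. Theorem~\ref{crossing thm} is proved in \S\ref{crossing sec}, which relies only on \S\ref{prelim sec} and a bound for Davenport--Schinzel sequences. Lower bounds are given in the appendix.

\section{Notational conventions}\label{notation sec}

The notation $A \lesssim_L B$ means that $A \leq CB$ for a constant $C$ depending only on $n$ and the parameters $L$. Logarithms are to base $2$, with $\ln$ reserved for the natural logarithm. The $L^2(\R^n)$ norm of a sublinear operator $T$ is written $\|T\|$, and pointwise inequalities are understood to hold almost everywhere.

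The Fourier transform is $\hat f(\xi) := \int e^{-2\pi i x \cdot \xi} f(x)\,\ud x$, and $P_{\Xi}$ is the multiplier operator with symbol $\chi_{\Xi}$. In estimating a maximal operator it suffices to consider $f \geq 0$ with $\|f\|_2 = 1$. Such a function is said to be \textit{normalised}, and determines the probability measure
\begin{equation*}
\mu(\Xi) := \int_{\Xi} |\hat f(\xi)|^2 \,\ud \xi = \|P_{\Xi} f\|_2^2.
\end{equation*}

\section{Preliminaries}\label{prelim sec}

\subsection{Switching directions} Since $\cM_{\bv} f \leq \cM_{(v_1)} \cdots \cM_{(v_k)} f$, the one-dimensional maximal theorem gives
\begin{equation}\label{single tuple}
\|\cM_{\bv}\| \lesssim_k 1
\end{equation}
uniformly in $\bv$. Moreover, if $\be = (e_1, \dots, e_l)$ and $a_1, \dots, a_l \in \R$, then dyadic decomposition in each variable shows that
\begin{equation}\label{tails}
\int_{\R^l} \Big|g\Big(x - \sum_{j=1}^l z_j a_j e_j\Big)\Big| \prod_{j=1}^l (1 + |z_j|)^{-2} \,\ud z \lesssim_l \cM_{\be} g(x).
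\end{equation}

\begin{definition} Let $K \geq 1$ and $\Xi \subseteq \R^n$. A tuple $\be = (e_1, \dots, e_l)$ is said to \textit{$K$-resolve} a vector $v$ \textit{off $\Xi$} if there are real numbers $\alpha_j$ such that
\begin{equation*}
v = \sum_{j=1}^l \alpha_j e_j \qquad \textrm{and} \qquad \sum_{j=1}^l |\alpha_j| |\xi \cdot e_j| \leq K |\xi \cdot v| \quad \textrm{for all $\xi \notin \Xi$.}
\end{equation*}
It $K$-resolves a tuple $\bv$ off $\Xi$ if it does so for each entry of $\bv$.
\end{definition}

This property is preserved if $v$ is replaced by a multiple, if vectors are appended to $\be$, or if $\Xi$ is enlarged. It allows one to trade $\cM_{\bv}$ for $\cM_{\be}$. The mechanism goes back to \cite{NSW}; see also \cite{ASV, DPsubspace}.

\begin{lemma}\label{switch lem} Let $\bv$ be a $k$-tuple. For $0 \leq i \leq L$ suppose the $l$-tuple $\be_i$ $K$-resolves $\bv$ off a measurable set $\Xi_i$. Given a normalised $f$, define
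\begin{equation*}
f_i := P_{(\Xi_0 \cap \dots \cap \Xi_{i-1}) \setminus \Xi_i} f \quad \textrm{for $0 \leq i \leq L$}, \qquad f_{L+1} := P_{\Xi_0 \cap \dots \cap \Xi_L} f,
\end{equation*}
where the empty intersection is $\R^n$. Then
\begin{equation*}
\cM_{\bv} f \lesssim_{k,l} K^l \sum_{i=0}^{L} \cM_{\be_i} f_i + \cM_{\bv} f_{L+1}.
\end{equation*}
\end{lemma}

\begin{proof} Fix Schwartz functions $\varphi, \psi$ on $\R$ such that $\varphi \geq \chi_{[-1,1]}$, $\hat \varphi$ is supported in $[-1,1]$ and $\hat\psi = 1$ on $[-1,1]$. Fix the scales $r_1, \dots, r_k$, write $w_h := r_h v_h$, and let
\begin{equation*}
Ag(x) := \int_{\R^k} g\Big(x - \sum_{h=1}^k t_h w_h\Big) \prod_{h=1}^k \varphi(t_h) \,\ud t.
\end{equation*}
The corresponding average in the definition of $\cM_{\bv} f$ is at most $Af = \sum_i Af_i$, and $|Af_{L+1}| \lesssim_k \cM_{\bv} f_{L+1}$ by \eqref{tails}. It therefore suffices to show that
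\begin{equation}\label{switch 1}
|Ag| \lesssim_{k,l} K^l \cM_{\be} g
\end{equation}
whenever $\be$ $K$-resolves $\bv$ off a set on which $\hat g$ vanishes.

Let $w_h = \sum_j \alpha_{h,j} e_j$ be the resolving expansions. Put $a_j := \max_h |\alpha_{h,j}|$ and write $\alpha_{h,j} = \theta_{h,j} a_j$ with $|\theta_{h,j}| \leq 1$. The symbol of $A$ is $\prod_h \hat\varphi(\xi \cdot w_h)$. Hence, wherever $(Ag)^{\wedge}(\xi) \neq 0$, one has $|\xi \cdot w_h| \leq 1$ for all $h$, and so $a_j |\xi \cdot e_j| \leq K$ for all $j$. The factor $\prod_j \hat\psi(K^{-1} a_j \xi \cdot e_j)$ can thus be inserted without changing $Ag$. After a change of variables this gives
\begin{equation*}
Ag(x) = \int_{\R^l} g\Big(x - \sum_{j=1}^l z_j a_j e_j\Big) \omega(z)\,\ud z,
\end{equation*}
where
\begin{equation*}
\omega(z) := \int_{\R^k} \prod_{h=1}^k \varphi(t_h) \prod_{j=1}^l K \psi\Big(K\Big(z_j - \sum_{h=1}^k \theta_{h,j} t_h\Big)\Big) \,\ud t.
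\end{equation*}
Since $|\psi(K(z - y))| \lesssim (1+|z|)^{-2}(1 + |y|)^2$ and $\varphi$ decays rapidly, it follows that $|\omega(z)| \lesssim_{k,l} K^l \prod_j (1+|z_j|)^{-2}$. Now \eqref{switch 1} is a consequence of \eqref{tails}.
\end{proof}

\subsection{Nested partitions} For curves, Lemma~\ref{switch lem} is applied along the branches of a tree, as in the proof of the Rademacher--Menshov theorem.

Let $W$ be a finite set and let $\cP_0, \dots, \cP_{L+1}$ be partitions of $W$, each refining the previous one, with $\cP_{L+1}$ consisting of singletons. Cells belonging to different partitions are regarded as distinct. For $i \geq 1$ and $J \in \cP_i$, let $J^{\uparrow} \in \cP_{i-1}$ be the cell containing $J$.

\begin{lemma}\label{tree lem} Let $f$ be normalised and let $\bv(s)$ be a $k$-tuple for each $s \in W$. Suppose that each cell $J \in \cP_0 \cup \dots \cup \cP_L$ is assigned a measurable set $\Xi_J \subseteq \R^n$ and $l$-tuples $\be_J(s)$, $s \in J$, such that for some $K, \Lambda, \Gamma \geq 1$:
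\begin{enumerate}[i)]
\item $\be_J(s)$ $K$-resolves $\bv(s)$ off $\Xi_J$;
\item $\|\max_{s \in J} \cM_{\be_J(s)}\| \leq \Lambda$;
\item $\#\cP_0 \leq \Gamma$, and $\sum_{J \in \cP_i} \mu(\Xi_{J^{\uparrow}}) \leq \Gamma$ for $1 \leq i \leq L+1$.
\end{enumerate}
Then $\|\max_{s \in W} \cM_{\bv(s)} f\|_2 \lesssim_{k,l} K^l (L+1) \Lambda \Gamma^{1/2}$.
\end{lemma}

\begin{proof} For each $s$, apply Lemma~\ref{switch lem} with the data of the cells containing $s$. The function $f_i$ depends only on the cell $J \in \cP_i$ containing $s$, and may be denoted $f_J$. It satisfies $\|f_J\|_2^2 \leq \mu(\Xi_{J^{\uparrow}})$ if $i \geq 1$, and $\|f_J\|_2 \leq 1$ if $i = 0$. Consequently, for $0 \leq i \leq L$,
\begin{equation*}
\Big\| \max_{J \in \cP_i} \max_{s \in J} \cM_{\be_J(s)} f_J \Big\|_2^2 \leq \Lambda^2 \sum_{J \in \cP_i} \|f_J\|_2^2 \leq \Lambda^2 \Gamma.
\end{equation*}
The term $i = L+1$ is bounded in the same way, using \eqref{single tuple}. Summing in $i$ completes the proof.
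\end{proof}

\subsection{Algebraic definitions}\label{alg sec} A subset of $\R^d$ is \textit{semialgebraic of complexity at most $E$} if it is a Boolean combination of sign conditions on at most $E$ real polynomials of degree at most $E$. The coefficients are unrestricted. The complexity of a map is that of its graph.

In \S\S\ref{overview sec}--\ref{frames sec} a parameter $E \geq 2$ is fixed, and the number of variables is always bounded in terms of $n$, $m$ and $k$. The exponent in an expression $E^{O(1)}$ depends only on these three numbers. A set or map is \textit{controlled} if its complexity is at most $E^{O(1)}$. A \textit{controlled list} is a non-empty collection of at most $E^{O(1)}$ controlled maps.

The following standard facts are used. The first three hold because, in a fixed number of variables, quantifier elimination and cylindrical decomposition have polynomial complexity \cite[Chapters 5, 11 and 14]{BPR}. For the last see \cite[Chapter 2]{BCR}.
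\begin{enumerate}[(A)]
\item A set defined from controlled sets, the field operations and the order by a first-order formula of bounded length is controlled.
\item If $Y \subseteq \R^q \times \R$ is controlled and has finite fibres over $\R^q$, then $Y$ is covered by the graphs of a controlled list of functions $\R^q \to \R$.
\item A controlled subset of $\R^n$ of dimension at most $m$ is covered by the images of a controlled list of maps $\R^m \to \R^n$.
\item Outside a finite set, a semialgebraic function $\R \to \R$ is locally either constant or $C^1$ with non-vanishing derivative.
\end{enumerate}
In (B) the cylindrical cells making up $Y$ are graphs. In (C) each cell is parametrised by inverting a coordinate projection. In both cases the maps are extended by zero; no continuity is ever required of them. Fact (A) will be used without comment.

\section{An overview of the argument}\label{overview sec}

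\subsection{Frames attached to a wall} Write points of $\R^m$ as $s = (p,u) \in \R^{m-1} \times \R$. The following proposition assigns to each frequency $\xi$ a few \textit{walls}, which are the graphs $u = y(p,\xi)$. It asserts that $\bg(p,u)$ is resolved by a frame attached to any other point $(p,a)$ of the same vertical line, except at those frequencies which have a wall closer to $u$ than $a$ is.

\begin{proposition}\label{frame prop} Let $\bg \colon \R^{m-1} \times \R \to (\R^n)^k$ be controlled. There exist
\begin{itemize}
\item a controlled list $\cY$ of functions $y \colon \R^{m-1} \times \R^n \to \R$,
\item a controlled list $\cF$ of maps $\be \colon \R^{m-1} \times \R \to (\R^n)^{nk}$,
\end{itemize}
for which, writing $\delta_{\xi}(p,u) := \min_{y \in \cY} |u - y(p,\xi)|$, the following holds.\medskip

\noindent\textup{\underline{Property (R)}} For all $p \in \R^{m-1}$ and $u, a \in \R$ there is some $\be \in \cF$ such that $\be(p,a)$ $E^{O(1)}$-resolves $\bg(p,u)$ off the set $\{\xi : \delta_{\xi}(p,u) < |u-a|\}$.
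\end{proposition}

It is essential that $u$ influences the frame only through the choice of $\be$ from a short list. The proof is postponed to \S\ref{frames sec}. Assuming the proposition, Theorem~\ref{multi thm} is now proved by induction on $m$, for all $k$ simultaneously. Fix $\bg$, $W$ and a normalised $f$.

\subsection{The case of curves} If $m = 1$, then the variable $p$ is absent and $W \subset \R$. Let $L := \lceil \log N \rceil$. For $0 \leq i \leq L$ let $\cP_i$ split $W$, from left to right, into blocks of $2^{L-i}$ consecutive points, the last block possibly being shorter. For a block $J$ with least element $a_J$ and greatest element $b_J$, define
\begin{equation*}
\Xi_J := \{ \xi : a_J < y(\xi) < b_J \textrm{ for some $y \in \cY$} \}.
\end{equation*}

Let $u \in J$ and let $a$ be whichever of $a_J$, $b_J$ is nearer to $u$. If $\xi \notin \Xi_J$, then $\delta_{\xi}(u) \geq |u-a|$. By Property (R), one of the $2\#\cF$ tuples $\be(a_J)$, $\be(b_J)$, $\be \in \cF$, therefore $E^{O(1)}$-resolves $\bg(u)$ off $\Xi_J$. In view of \eqref{single tuple}, conditions i) and ii) of Lemma~\ref{tree lem} hold with $K, \Lambda \leq E^{O(1)}$.

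The intervals $(a_J, b_J)$ with $J \in \cP_i$ are disjoint, so that $\sum_{J \in \cP_i} \mu(\Xi_J) \leq \#\cY$. Each block has at most two children, and hence iii) holds with $\Gamma = 2\#\cY$. It follows that
\begin{equation*}
\Big\| \max_{u \in W} \cM_{\bg(u)} f \Big\|_2 \leq E^{O(1)} \log N.
\end{equation*}

\subsection{Descending one dimension} Now suppose $m \geq 2$.

\begin{key estimate} For every integer $r \geq 1$ there is a partition of $W$ into at most $rE^{O(1)}$ classes $W_c$, and there are controlled maps $\bg_c \colon \R^{m-1} \to (\R^n)^{nk}$, such that
\begin{equation}\label{key}
\Big\| \max_{s \in W} \cM_{\bg(s)} f \Big\|_2^2 \leq E^{O(1)} \Big( \frac{N}{r} + \sum_c \Big\| \max_{(p,u) \in W_c} \cM_{\bg_c(p)} f \Big\|_2^2 \Big).
\end{equation}
\end{key estimate}

\begin{proof} Let $\xi_1, \dots, \xi_r$ be independent random frequencies with law $\mu$. For $s \in W$ define
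\begin{equation*}
\rho(s) := \min_{1 \leq i \leq r} \delta_{\xi_i}(s), \qquad \Xi_s := \{ \xi : \delta_{\xi}(s) < \rho(s) \}.
\end{equation*}
If $\xi_0$ is a further independent sample, then the expectation of $\mu(\Xi_s)$ is the probability that $\delta_{\xi_0}(s)$ is strictly the smallest of $\delta_{\xi_0}(s), \dots, \delta_{\xi_r}(s)$. By symmetry this is at most $1/(r+1)$. One may therefore fix $\xi_1, \dots, \xi_r$ so that
\begin{equation}\label{small mass}
\sum_{s \in W} \mu(\Xi_s) \leq N/r.
\end{equation}

Given $s = (p,u) \in W$, choose $i$ and $y \in \cY$ such that $a := y(p,\xi_i)$ satisfies $|u - a| = \rho(s)$. By Property (R) there is some $\be \in \cF$ such that $\be(p,a)$ $E^{O(1)}$-resolves $\bg(s)$ off $\Xi_s$. Sort the points of $W$ according to the label $c := (i, y, \be)$, which takes at most $rE^{O(1)}$ values, and set
\begin{equation*}
\bg_c(p) := \be\big(p, y(p,\xi_i)\big).
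\end{equation*}
Since $\xi_i$ is now a constant, $\bg_c$ is controlled.

For $s = (p,u) \in W_c$, Lemma~\ref{switch lem} with $L = 0$ and $f_0 = f - P_{\Xi_s} f$ gives
\begin{equation*}
\cM_{\bg(s)} f \leq E^{O(1)} \big( \cM_{\bg_c(p)} f + h_s \big), \qquad h_s := \cM_{\bg_c(p)} P_{\Xi_s} f + \cM_{\bg(s)} P_{\Xi_s} f.
\end{equation*}
By \eqref{single tuple}, $\|h_s\|_2^2 \lesssim_k \mu(\Xi_s)$. To obtain \eqref{key}, dominate the maximum of the $h_s$ and the maximum over $c$ by $\ell^2$ sums, and apply \eqref{small mass}.
\end{proof}

\begin{remark} The label $c$ selects a hypersurface $u = y(p,\xi_i)$ in the parameter space. Applying the key estimate to $\bg_c$ selects a hypersurface inside that one, and so on down to a curve. Each direction is thereby attached to a nested family of varieties and to a sequence of scales $\rho$, which together are the counterpart of a \textit{multigrain} in \cite{HZ}. The final frame depends on every member of the chain, but not on the scales: these are absorbed by the supremum in $\cM$.
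\end{remark}

\subsection{Fixing the exponents and concluding the argument} Let $\theta := \frac{m-2}{m-1}$. By the induction hypothesis, applied to $\bg_c$ and the projection of $W_c$ to $\R^{m-1}$, each non-empty class contributes at most
\begin{equation*}
E^{O(1)} (\#W_c)^{\theta} (\log N)^{\frac{2}{m-1}}
\end{equation*}
to the sum in \eqref{key}. By H\"older's inequality, the sum of $(\#W_c)^{\theta}$ over these classes is at most $E^{O(1)} r^{1-\theta} N^{\theta}$. Thus,
\begin{equation*}
\Big\| \max_{s \in W} \cM_{\bg(s)} f \Big\|_2^2 \leq E^{O(1)} \Big( \frac{N}{r} + r^{\frac{1}{m-1}} N^{\frac{m-2}{m-1}} (\log N)^{\frac{2}{m-1}} \Big).
\end{equation*}
Take $r := \lceil (N/\log^2 N)^{1/m} \rceil$, which is comparable to $(N/\log^2 N)^{1/m}$. Both terms in the bracket are then $O\big(N^{(m-1)/m} (\log N)^{2/m}\big)$. This closes the induction and proves Theorem~\ref{multi thm}.

To deduce Theorem~\ref{main thm}, take $E := D$ and use (C) to cover $Z$ by the images of $D^{O(1)}$ controlled maps $\R^m \to \R^n$. For each of these maps, choose one preimage of every point of $V$ in its image and apply Theorem~\ref{multi thm} with $k = 1$. Since $M_V f \leq 2\max_{v \in V} \cM_{(v)} f$, summing the resulting bounds concludes the proof. \hfill $\Box$

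\section{Constructing the frames: verifying Property (R)}\label{frames sec}

\subsection{Two inequalities in one variable} The first lemma bounds a derivative by the function. In qualitative form it is a familiar consequence of the preparation theorem \cite{Parusinski}. A direct proof is given, which yields polynomial constants.

\begin{lemma}\label{upper lem} Let $g \colon \R^q \times \R \to \R$ be controlled. There is a controlled list $\cY$ of functions $\R^q \to \R$ such that, whenever $u \neq y(p)$ for all $y \in \cY$, the function $g(p, \cdot)$ is differentiable at $u$ and
\begin{equation*}
|\partial_u g(p,u)| \min_{y \in \cY} |u - y(p)| \leq E^{O(1)} |g(p,u)|.
\end{equation*}
\end{lemma}

\begin{proof} Say that $(p,u)$ is \textit{regular} if, on some open interval containing $u$, either $g(p,\cdot)$ vanishes identically, or it is $C^1$ and nowhere zero and $|\partial_u g/g|$ is constant, strictly increasing or strictly decreasing. The irregular points form a controlled set, whose fibres are finite by (D). Let $\cY$ be the list provided by (B).

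Fix $(p,u)$ with $\rho := \min_{y} |u - y(p)| > 0$ and suppress $p$. The four alternatives above are open and mutually exclusive, so one of them holds throughout $(u - \rho, u+\rho)$. If $g$ vanishes there, then there is nothing to prove. Otherwise put $\lambda := \rho|g'(u)/g(u)|$. By monotonicity, $|g'/g| \geq \lambda/\rho$ on one half $I$ of this interval. It remains to show that $\lambda \leq E^{O(1)}$.

The graph of $g$ has empty interior, so it lies in the zero set of the product of the non-zero polynomials which define it. Thus
\begin{equation*}
\sum_{i=0}^d q_i(t) g(t)^i = 0 \qquad \textrm{for all $t \in \R$},
\end{equation*}
where $2 \leq d \leq E^{O(1)}$ and the $q_i$ are polynomials of degree at most $d$, not all zero. For all but finitely many $t \in I$, the two largest terms of this sum are non-zero and their moduli differ by a factor of at most $d$. There are at most $d^2$ pairs of indices. Hence there exist $i \neq j$ such that
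\begin{equation*}
F := (i-j) \ln|g| + \ln|q_i| - \ln|q_j|
\end{equation*}
satisfies $|F| \leq \ln d$ on a subset of $I$ of measure at least $\rho/d^2$.

Delete from $I$ all points within $\rho/(8d^3)$ of the real part of a root of $q_iq_j$. This removes measure at most $\rho/(2d^2)$ and leaves at most $2d+1$ intervals, on which
\begin{equation*}
|q_i'/q_i| + |q_j'/q_j| \leq 16d^4/\rho.
\end{equation*}
Suppose $\lambda \geq 32d^4$. On each of these intervals $F'$ is then continuous and $|F'| \geq \lambda/(2\rho)$, so that $|F| \leq \ln d$ on a set of measure at most $4\rho \lambda^{-1} \ln d$. It follows that
\begin{equation*}
\frac{\rho}{2d^2} \leq (2d+1) \frac{4\rho \ln d}{\lambda},
\end{equation*}
and so $\lambda \leq 24d^4$, a contradiction. Therefore $\lambda < 32d^4$.
\end{proof}

The second lemma goes in the opposite direction, and is obtained by applying the first to inverse functions.

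\begin{lemma}\label{lower lem} Let $g \colon \R^q \times \R \to \R$ be controlled. There is a controlled list $\mathcal{C}$ of functions $\R^q \to \R$ such that
\begin{equation*}
\min_{c \in \mathcal{C}} |g(p,h) - c(p)| \leq E^{O(1)} |h| |\partial_h g(p,h)|
\end{equation*}
whenever $g(p,\cdot)$ is differentiable at $h$.
\end{lemma}

\begin{proof} By (B) and (D) there is a controlled list $\mathcal{B}$ of functions $\R^q \to \R$ such that, on each component of $\R \setminus \{b(p) : b \in \mathcal{B}\}$, the function $g(p,\cdot)$ is either constant or $C^1$ with non-vanishing derivative. Given $b, b' \in \mathcal{B} \cup \{\pm\infty\}$, let $G_{b,b'}(p,z)$ be the solution $h \in (b(p), b'(p))$ of $g(p,h) = z$ if there is exactly one, and $0$ otherwise. These functions are controlled. Let $\mathcal{C}$ consist of:
\begin{itemize}
\item the functions $g(p, b(p))$ for $b \in \mathcal{B}$;
\item a list, provided by (B), whose graphs contain every $(p,z)$ such that $g(p,\cdot) \equiv z$ on an open interval;
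\item the lists obtained by applying Lemma~\ref{upper lem} to the $G_{b,b'}$.
\end{itemize}

Fix $(p,h)$ and let $z := g(p,h)$. One may assume that $z \neq c(p)$ for all $c \in \mathcal{C}$. Then $h$ lies in a component $(b(p), b'(p))$ on which the derivative of $g(p,\cdot)$ does not vanish. Near $z$, the function $G_{b,b'}(p,\cdot)$ is the inverse of $g(p,\cdot)$ on this component. Its value at $z$ is $h$ and its derivative is $1/\partial_h g(p,h)$, so the desired inequality is that of Lemma~\ref{upper lem}.
\end{proof}

\subsection{Induction on the ambient dimension} The frames are built by normalising one coordinate, differentiating, and then integrating back. A similar alternation is used in \cite{DPcurves} to put algebraic curves into monomial form.

\begin{proof}[Proof (of Proposition~\ref{frame prop})] It suffices to treat a single map $\gamma = (\gamma^1, \dots, \gamma^n)$ into $\R^n$: for a $k$-tuple one takes the union of the $k$ lists of walls, and all concatenations of one frame from each of the $k$ lists of frames. The case $k = 1$ is proved by induction on $n \geq 1$, with the additional requirement that every $\be(p,a)$ is a basis of $\R^n$. For $n=1$ one may take the constant basis $(1)$ and $\cY := \{0\}$. Let $n \geq 2$.

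Property (R) is preserved when $\cY$ or $\cF$ is enlarged, so different triples $(p,u,a)$ can be treated separately. If $\gamma(p,u) = 0$, then any basis will do. Otherwise some coordinate of $\gamma(p,u)$ is non-zero, and by symmetry it suffices to construct lists which deal with the case $\gamma^n(p,u) \neq 0$.

To deal with $u = a$, include the basis obtained from the standard one by replacing its last vector with $\gamma(p,a)$; where $\gamma^n(p,a) = 0$, the standard basis is left unchanged. Henceforth suppose $h := u - a \neq 0$. Define
\begin{equation*}
g := (\gamma^1, \dots, \gamma^{n-1})/\gamma^n
\end{equation*}
where $\gamma^n \neq 0$, and $g := 0$ elsewhere. As $\gamma(p,u)$ is a multiple of $(g(p,u), 1)$, it is enough to resolve the latter vector. Let $g'$ equal $\partial_u g$ where this exists, and $0$ elsewhere. Write $\xi = (\xi', \xi_n)$.\medskip

\noindent\underline{The walls.} The induction hypothesis, applied to $g'$, provides a list of walls $y(p,\xi')$ and a list $\cF'$ of bases $\bb(p,a) = (b_1, \dots, b_{n-1})$ of $\R^{n-1}$. Let $\cY$ consist of:
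\begin{enumerate}[i)]
\item these walls;
\item the list given by Lemma~\ref{upper lem} for $\xi \cdot (g(p,u),1)$, with $(p,\xi)$ as the parameter;
\item a list of functions of $p$ whose graphs contain every $(p,u)$ at which $g(p,\cdot)$ is not differentiable, as provided by (B) and (D).
\end{enumerate}\medskip

\noindent\underline{The frames.} For each $\bb \in \cF'$ define controlled functions $\theta_i$ by
\begin{equation*}
g(p, a+h) = \sum_{i=1}^{n-1} \theta_i(p,a,h)\, b_i(p,a).
\end{equation*}
Apply Lemma~\ref{lower lem} to $\theta_i$, with $(p,a)$ as the parameter, to obtain a list $\mathcal{C}_{\bb,i}$. For every $\bb \in \cF'$ and every choice of $c_i \in \mathcal{C}_{\bb,i}$, $1 \leq i \leq n-1$, include in $\cF$ the basis
\begin{equation*}
e_i := (b_i, 0) \quad \textrm{for $1 \leq i \leq n-1$}, \qquad e_n := \Big( \sum_{i=1}^{n-1} c_i b_i,\, 1 \Big).
\end{equation*}
These vectors are functions of $(p,a)$ alone, and $\cF$ is a controlled list.\medskip

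\noindent\underline{Verifying the property.} Fix $(p,u,a)$ as above, and call $\xi$ \textit{distant} if $\delta_{\xi}(p,u) \geq |h|$. If $g(p,\cdot)$ is not differentiable at $u$, then by iii) there are no distant frequencies and any basis will do. Otherwise
\begin{equation*}
g'(p,u) = \sum_{i=1}^{n-1} \partial_h\theta_i(p,a,h)\, b_i(p,a)
\end{equation*}
for each $\bb \in \cF'$, and this expansion is unique. By i) and the induction hypothesis, $\bb$ can be chosen so that
\begin{equation}\label{frame 1}
\sum_{i=1}^{n-1} |\partial_h \theta_i| |\xi' \cdot b_i| \leq E^{O(1)} |\xi' \cdot g'(p,u)| \qquad \textrm{for all distant $\xi$.}
\end{equation}
By Lemma~\ref{lower lem}, the $c_i$ can then be chosen so that
\begin{equation}\label{frame 2}
|\theta_i(p,a,h) - c_i(p,a)| \leq E^{O(1)} |h| |\partial_h \theta_i(p,a,h)|.
\end{equation}
Neither choice involves $\xi$. In the resulting basis,
\begin{equation}\label{frame 3}
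(g(p,u), 1) = e_n + \sum_{i=1}^{n-1} (\theta_i - c_i) e_i.
\end{equation}
For distant $\xi$, the inequalities \eqref{frame 2} and \eqref{frame 1}, followed by ii), give
\begin{equation*}
\sum_{i=1}^{n-1} |\theta_i - c_i| |\xi \cdot e_i| \leq E^{O(1)} |h| |\xi' \cdot g'(p,u)| \leq E^{O(1)} |\xi \cdot (g(p,u),1)|.
\end{equation*}
The remaining term $|\xi \cdot e_n|$ obeys the same bound, by \eqref{frame 3} and the triangle inequality. This is Property (R).
\end{proof}

\section{Curves with finitely many crossings}\label{crossing sec}

No derivatives are available in the setting of Theorem~\ref{crossing thm}. The nested varieties are therefore replaced by nested linear subspaces, and the descent takes place in the ambient dimension. Implicit constants in this section may depend on $D$ and $\varepsilon$.

Let $K_n(N)$ denote the supremum of $\|\max_j \cM_{(v_j)}\|$ over all $D$-crossing sequences in $\R^n$ of length at most $N$. It suffices to show that, for every $\varepsilon > 0$,
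\begin{equation}\label{crossing rec}
K_3(N) \lesssim (\log N)^{1+\varepsilon}, \qquad K_n(N) \lesssim (\log N)^{1+\varepsilon} K_{n-1}(N) \quad \textrm{for $n \geq 4$.}
\end{equation}
Fix such a sequence and a normalised $f$. Zero terms may be discarded, so assume that $v_1, \dots, v_N \neq 0$. Fix a vector $e \neq 0$ which is not parallel to any $v_j$.

\subsection{Choosing the hyperplanes} For $\eta \in \R^n$ with $\eta \cdot e \neq 0$, let
\begin{equation*}
\pi_{\eta} v := v - \frac{\eta \cdot v}{\eta \cdot e}\, e, \qquad F_{\eta}(j) := \frac{|\eta \cdot v_j|}{|\eta \cdot e|}.
\end{equation*}
Thus $\pi_{\eta}$ is the projection onto $\eta^{\perp}$ along $e$. Given an interval of indices $J$, define
\begin{equation*}
\Xi(\eta, J) := \{ \xi : |\xi \cdot v_j| < F_{\eta}(j)|\xi \cdot e| \textrm{ for some $j \in J$} \}.
\end{equation*}

Let $\lambda_s(k)$ be the greatest length of a word on $k$ letters in which adjacent letters are distinct and no two letters alternate along a subword of length $s+2$. Szemer\'edi \cite{Szemeredi} proved that $\lambda_s(k) \lesssim_s k \log^* k$ for $k \geq 2$, where $\log^*$ is the iterated logarithm. In particular,
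\begin{equation}\label{DS}
\lambda_{2D}(k) \lesssim k (\log k)^{\varepsilon} \qquad \textrm{for $k \geq 2$.}
\end{equation}
The next lemma is a version of the shallow cutting lemma of \cite{Matousek}.

\begin{lemma}\label{cutting lem} For every integer $r \geq 1$, the set $\{1, \dots, N\}$ can be partitioned into at most $2\lambda_{2D}(3r+1)$ intervals $J$, for each of which there is some $\eta$ with $\mu(\Xi(\eta, J)) \leq 1/r$.
\end{lemma}

\begin{proof} Call an interval \textit{good} if such an $\eta$ exists. Singletons are good, since one may take $\eta \cdot v_j = 0$. Working from left to right, partition the indices into maximal good intervals $J_1, \dots, J_T$. For $t < T$, the interval $J_t^+$ formed by adding the next index to $J_t$ is not good.

Let $k := 3r+1$ and let $\xi_1, \dots, \xi_k$ be independent with law $\mu$. Since $\mu$ is absolutely continuous and $v_j$ is not parallel to $e$, the variable $F_{\xi_i}(j)$ is almost surely defined and has no atoms. Almost surely, then, there is a unique index $a(j)$ minimising $i \mapsto F_{\xi_i}(j)$.

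Writing $\tilde\xi := \xi/(\xi \cdot e)$, one has
\begin{equation*}
F_{\xi}(j)^2 - F_{\eta}(j)^2 = \big((\tilde\xi - \tilde\eta) \cdot v_j\big) \big((\tilde\xi + \tilde\eta) \cdot v_j\big),
\end{equation*}
which changes sign at most $2D$ times. Hence no two letters of $a(1), \dots, a(N)$ alternate along a subword of length $2D+2$. Consequently, there are at most $\lambda_{2D}(k) - 1$ indices $j$ with $a(j) \neq a(j+1)$.

On the other hand, fix $t < T$ and $j_0 \in J_t$. If $a \equiv i$ on $J_t^+$, then none of the other samples lies in $\Xi(\xi_i, J_t^+)$. This set has measure greater than $1/r$. Its measure is also at least $\mu\{\xi : F_{\xi}(j_0) < F_{\xi_i}(j_0)\}$, which is a uniform random variable on $[0,1]$. The probability that $a$ is constant on $J_t^+$ is therefore at most
\begin{equation*}
k \int_0^1 \big(1 - \max\{r^{-1}, z\}\big)^{k-1} \,\ud z \leq \Big(\frac{k}{r} + 1\Big)\Big(1 - \frac1r\Big)^{3r} \leq 5\exp(-3) < \frac12.
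\end{equation*}
With probability at least $1/2$ there is thus some $j \in J_t$ with $a(j) \neq a(j+1)$. Taking expectations, $(T-1)/2 \leq \lambda_{2D}(k) - 1$, and the lemma follows.
\end{proof}

Let $\Sigma(J)$ be the set of $\xi$ for which the numbers $\xi \cdot v_j$, $j \in J$, are not all of the same strict sign. The weights
\begin{equation*}
w_j := \mu\{\xi : (\xi \cdot v_j)(\xi \cdot v_{j+1}) < 0\}
\end{equation*}
have sum at most $D$, and $\mu(\Sigma(J))$ is at most the sum of the $w_j$ with $j, j+1 \in J$. Working from left to right once more, one obtains a partition into at most $Dr + 1$ intervals $J$ with $\mu(\Sigma(J)) \leq 1/r$.

\subsection{Concluding the argument} Let $L := \lceil \log N \rceil$. For $0 \leq i \leq L$, let $\cP_i$ be the common refinement of the two partitions just constructed, taken over $r = 1, 2, 4, \dots, 2^i$. A common refinement of partitions into intervals has no more cells than the partitions have in total, so \eqref{DS} implies that
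\begin{equation*}
\#\cP_i \lesssim 2^i (\log N)^{\varepsilon}.
\end{equation*}
Each $J \in \cP_i$ inherits a vector $\eta_J$ such that $\Xi_J := \Xi(\eta_J, J) \cup \Sigma(J)$ has measure at most $2^{1-i}$. Since $N \leq 2^L$, condition iii) of Lemma~\ref{tree lem} holds with $\Gamma \lesssim (\log N)^{\varepsilon}$.

Fix $J$ and write $\pi := \pi_{\eta_J}$. If $j \in J$ and $\xi \notin \Xi_J$, then
\begin{equation}\label{no cancel}
|\xi \cdot (v_j - \pi v_j)| = F_{\eta_J}(j) |\xi \cdot e| \leq |\xi \cdot v_j|.
\end{equation}
Hence the pair $(e, \pi v_j)$ $3$-resolves $v_j$ off $\Xi_J$. The sequence $(\pi v_j)_{j \in J}$ is a linear image of a $D$-crossing sequence, and so is itself $D$-crossing. It lies in the hyperplane $\eta_J^{\perp}$, so by Fubini's theorem and \eqref{single tuple},
\begin{equation*}
\Big\| \max_{j \in J} \cM_{(e, \pi v_j)} \Big\| \lesssim K_{n-1}(N).
\end{equation*}
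Lemma~\ref{tree lem} now yields the second inequality in \eqref{crossing rec}.

If $n = 3$, then one can do better. The vectors $\pi v_j$, $j \in J$, lie in a plane, so the convex cone which they generate is generated by four of them, say $e_1, \dots, e_4$, with repetitions allowed. Write $\pi v_j = \sum_i \alpha_i e_i$ with $\alpha_i \geq 0$. For $\xi \notin \Xi_J$ the numbers $\xi \cdot v_j$, $j \in J$, have a common sign, and by \eqref{no cancel} each $\xi \cdot \pi v_j$ is zero or has this sign. Therefore
\begin{equation*}
\sum_{i=1}^4 \alpha_i |\xi \cdot e_i| = |\xi \cdot \pi v_j| \leq 2|\xi \cdot v_j|.
\end{equation*}
The single tuple $(e, e_1, \dots, e_4)$ thus $3$-resolves every $v_j$, $j \in J$, off $\Xi_J$, and Lemma~\ref{tree lem} applies with $\Lambda \lesssim 1$. This gives the first inequality in \eqref{crossing rec} and proves Theorem~\ref{crossing thm}. \hfill $\Box$

\appendix

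\section{Deriving the lower bounds}

Let $Z \subseteq S^{n-1}$ be semialgebraic of dimension $m \geq 1$. The usual radial examples (see \cite[\S2]{DPsurvey}) can be transplanted to $Z$ as follows; the constants here depend on $Z$.

The cone over $Z$ has dimension $m+1$. Its image under some coordinate projection $\pi \colon \R^n \to \R^{m+1}$ therefore contains a non-empty open cone $U$. For large $N$ one may choose $V \subseteq Z$, with $\#V \leq N$, such that the directions of $\pi V$ are $\delta$-dense in $U \cap S^m$, where $\delta$ is comparable to $N^{-1/m}$. Testing $M_V$ on the product of $g \circ \pi$ with the characteristic function of a large cube in the remaining variables, and letting the cube expand, shows that $\|M_V\| \gtrsim \|M_{\pi V}\|$.

Every $x \in U$ with $2 \leq |x| \leq \delta^{-1}$ lies on a line, with direction in $\pi V$, which passes within distance $1$ of the origin. If $m \geq 2$, then take $g := \chi_{B(0,2)}$. At such points $M_{\pi V} g(x) \gtrsim |x|^{-1}$, and so
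\begin{equation*}
\|M_V\| \gtrsim \delta^{-\frac{m-1}{2}} \gtrsim N^{\frac{m-1}{2m}}.
\end{equation*}
If $m = 1$, then take $g(x) := (1 + |x|)^{-1}\chi_{B(0, 2/\delta)}(x)$. In this case $\|g\|_2^2 \lesssim \log N$, whilst $M_{\pi V} g(x) \gtrsim |x|^{-1} \log |x|$ at the same points. Thus $\|M_{\pi V} g\|_2^2 \gtrsim (\log N)^3$, and $\|M_V\| \gtrsim \log N$.

\end{document}
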